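\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newcommand{\D}{\mathbf{D}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SR}{\mathcal{SR}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[lem]{Example}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
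Ganatra and Pomerleano constructed a multiplicative spectral sequence from the
log cohomology of a normal crossings pair $(M,\D)$, polarized by $L$, to the
symplectic cohomology of $X=M\setminus\D$. We show that its later pages follow
the log minimal model program with scaling. For every pair and every
coefficient field, the part of the first page attached to a zero-dimensional
stratum persists until the stratum enters the stable base locus of
$L+r(K_M+\D)$, and is generically killed by $d_r$ for exactly that value of
$r$. This determines the leading asymptotics of every page and of $SH^*(X)$.
Applications include (a) a birational characterization of the affine varieties
with maximal growth rate and (b) the exact growth rate when $K_M+\D$ is nef.
\end{abstract}
\title[Symplectic cohomology and the minimal model program]{Symplectic
cohomology of affine varieties and the minimal model program}
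\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A compactification of an affine variety supplies generators for its symplectic
cochain complex, and so bounds symplectic cohomology from above. Deciding which
generators cancel is harder, since this depends on rational curves which may be
multiply covered or lie in the boundary. This paper shows that, to leading
order, the cancellation can be read off from linear systems.

Let $X=M\setminus\D$, where $M$ is a smooth connected complex projective
variety of dimension $n\geq1$ and $\D=D_1\cup\dots\cup D_k$ is a strict normal
crossings divisor. Fix an ample divisor $L=\sum\kappa_iD_i$ with
$\kappa_i\in\Z_{>0}$. A \emph{stratum} is a connected component $Z$ of some
$D_I=\bigcap_{i\in I}D_i$, including $Z=M$. Let $\mathring N_Z$ be the
$(\C^*)^I$-bundle of normal vectors with all components non-zero, over the open
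part of $Z$. The log cohomology ring is
\[
 H^*_{log}(M,\D)=\bigoplus_{(\bv,Z)}H^*(\mathring N_Z;\kk)\,t^{\bv},
\]
where $\bv\in\Z_{\geq0}^k$ has support exactly $I$. It is graded by the weight
$w(\bv)=\sum\kappa_iv_i$. The main theorem of Ganatra and Pomerleano
\cite[Theorem 1.1]{GP2} is a multiplicative spectral sequence
\begin{equation}\label{eq:ss}
 E_1\cong H^*_{log}(M,\D)\ \Longrightarrow\ SH^*(X),
\end{equation}
in which $d_r$ lowers weight by $r$. Our subject is the pages after the first.

Put $K=K_M+\D$, write $\B(-)$ for the stable base locus, and attach to each
stratum the threshold
\[
 \tau(Z)=\sup\{r\in\Q_{\geq0}: Z\not\subset\B(L+rK)\}\in(0,\infty].
\]
It is infinite exactly when $Z$ is not contained in the diminished base locus
$\B_-(K)=\bigcup_{\epsilon>0}\B(K+\epsilon L)$.

We call a zero-dimensional stratum $p\in D_I$ a \emph{corner}, and set
$\kappa(p)=\prod_{i\in I}\kappa_i$. Corners account for all but $O(w^{n-1})$
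dimensions of $E_1$ in weights at most $w$. We will see that the
Stanley--Reisner ring $\SR=\bigoplus H^0(\mathring N_Z)t^{\bv}$ consists of
permanent cycles, so that every page is an $\SR$-module. Each corner gives an
$n$-dimensional component of $\operatorname{Spec}\SR$, and $\rk_p$ denotes the
generic rank along it.

\begin{thm}\label{thm:main}
For every $(M,\D,L)$ and every field $\kk$, the spectral sequence
\eqref{eq:ss} has the following properties.
\begin{enumerate}
\item[(i)] Let $Z$ be a stratum and $r<\tau(Z)$. If a class in $E_1$ is killed
by $d_1,\dots,d_r$, then each of its components in
$H^*(\mathring N_Z)t^{\bv}$ vanishes on a dense Zariski open subset of
$\mathring N_Z$.
\item[(ii)] If $p$ is a corner, then $\tau(p)$ is an integer or $\infty$, and
for $1\leq r\leq\infty$
\[
 \rk_pE_r=\begin{cases}2^n& r\leq\tau(p),\\ 0& r>\tau(p).\end{cases}
\]
\item[(iii)] For $1\leq r\leq\infty$, the part of $E_r$ of weight at most $w$
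has dimension
\[
 \frac{2^n}{n!}\Bigl(\sum_{\tau(p)\geq r}\frac1{\kappa(p)}\Bigr)w^n+O(w^{n-1}).
\]
In particular,
\begin{equation}\label{eq:weyl}
 \dim F_wSH^*(X)=\frac{2^n}{n!}\Bigl(\sum_{p\notin\B_-(K_M+\D)}
 \frac1{\kappa(p)}\Bigr)w^n+O(w^{n-1}).
\end{equation}
\end{enumerate}
\end{thm}

Thus the page number is the time parameter of the minimal model program with
scaling of $L$. The theorem also gives a necessary condition for degeneration
at $E_1$: no corner may lie in $\B_-(K)$.

The proof has two parts. We first arrange that log PSS solutions are
holomorphic for the integrable complex structure near their marked point. A
sphere bubble at that point is then seen as a drop in the pole order of a
meromorphic disc in $X$, and the differentials of \eqref{eq:ss} become boundary
maps between spaces of such discs. We then study when the pole order can drop.
A section of a multiple of $L+rK$ forbids a general disc from being reached by
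a drop of weight less than $r$. Conversely, when the minimal model program
reaches a corner it contracts a boundary curve through it. Near this curve we
find a degeneration of weight exactly $\tau(p)$ and show that it has
multiplicity one, which is why the characteristic of $\kk$ plays no role.

\subsection{Growth rates}
The growth rate $\Gamma(X)$ of symplectic cohomology is an invariant of the
Liouville manifold underlying $X$, introduced by Seidel \cite{Se}. McLean
\cite{Mc} proved that it is at most the largest codimension of a stratum.

\begin{cor}\label{cor:growth}
Over any field:
\begin{enumerate}
\item[(a)] $\Gamma(X)=n$ if some corner lies outside $\B_-(K_M+\D)$, and
$\Gamma(X)\leq n-1$ otherwise. The existence of such a corner therefore depends
only on the Liouville manifold underlying $X$.
\item[(b)] $\Gamma(X)\geq\codim_\C Z$ for each stratum
$Z\not\subset\B_-(K_M+\D)$. If $K_M+\D$ is nef, McLean's bound is an equality.
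\item[(c)] If $K_M+\D\sim0$ and $\D$ has a corner, then
$\dim F_wSH^j(X)/\dim F_wSH^0(X)\to\binom nj$ for every $j$.
\end{enumerate}
\end{cor}

Part (c) gives the ranks expected of polyvector fields on an $n$-dimensional
mirror.

\subsection{Strata of positive dimension}
Theorem \ref{thm:main} does not determine $E_\infty$ along the remaining
strata, and its two most natural strengthenings are false. The vanishing in
(ii) already fails for one-dimensional strata (Example \ref{ex:quadric}). Also,
nefness of $K$ does not imply degeneration at $E_1$, even rationally and for
log Calabi--Yau surfaces (Example \ref{ex:dp7}).

\subsection{Comparison with other work}
Ganatra and Pomerleano prove degeneration when certain spheres are absent or
their counts vanish. Pomerleano \cite{Po} proves degeneration in degree zero
for all log Calabi--Yau pairs. For a smooth divisor, under monotonicity
assumptions, Diogo and Lisi \cite{DL} express the differential through
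Gromov--Witten invariants.

Building on Drinfeld \cite{Dr2}, Budur \cite{Bu} defines a cohomology ring from
the formal loop space of $X$, with a spectral sequence having the same first
page as \eqref{eq:ss}. He conjectures that it agrees with $SH^*(X;\Q)$, and
identifies it with polyvector fields for log Calabi--Yau pairs with a corner
and smooth mirror. The complex in \S\ref{sec:arcs} is an analytic, purely
additive counterpart of his. We prove the comparison with Floer theory that we
need, and use none of his results. The idea of imposing jet constraints on a
PSS map to reach arc spaces is McLean's, from his lectures on the arc--Floer
conjecture. Our local models adapt Drinfeld's proof \cite{Dr1} of the
Grinberg--Kazhdan theorem.

On the birational side, Lemma \ref{lem:lower} is in the spirit of the work of
de Fernex and Docampo on the Nash problem \cite{dFD}. Following strata through
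a minimal model program is the method of de Fernex--Koll\'ar--Xu \cite{dFKX}
and Nicaise--Xu \cite{NX}.

\subsection{Overview of paper}
In \S\ref{sec:form} we fix the symplectic data. In \S\ref{sec:arcs} we describe
the differentials of \eqref{eq:ss} in terms of arcs. In \S\ref{sec:mmp} we
relate degenerations of arcs to $\tau$. The proofs of Theorem \ref{thm:main}
and Corollary \ref{cor:growth}, and the examples, are in \S\ref{sec:comp}.

\subsection*{Conventions}
Coefficients lie in a field $\kk$. Complexes are $\Z/2$-graded unless $K\sim0$,
and $F_w$ means weight at most $w$. We form \eqref{eq:ss} using the symplectic
form of Lemma \ref{lem:tame}. A divisor and its birational transforms are
denoted by the same letter.

\section{An adapted symplectic form taming the complex structure}\label{sec:form}

The construction of \cite[\S2]{GP2} begins by deforming a K\"ahler form
$\omega_0$ in the class of $L$ to a form with a \emph{regularization}. This is
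a compatible system of tubular neighborhoods $\pi_I$ of the $D_I$, with squared
norms $\rho_i$ and connection forms $\theta_i$, in which the form is
$\pi_I^*(\omega|_{D_I})+\frac12\sum_{i\in I}d(\rho_i\theta_i)$. We need to make
this choice without losing the integrable complex structure $J$.

\begin{lem}\label{lem:tame}
There is a symplectic form $\omega$, cohomologous to $\omega_0$, which tames
$J$ and has a regularization.
\end{lem}
\begin{proof}
Some deformation of $\omega_0$ has a regularization \cite{Mc,MTZ}. Keep its
data $\pi_I,\rho_i,\theta_i$ and discard the form. Fix a cutoff $\beta$ equal
to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $f:M\to M$ be the composite
of the commuting maps which multiply the $i$th normal coordinate by
$\beta(\rho_i/\delta^2)$. Choose a function $g$, supported in a fixed small
interval, with $g(\rho)=\lambda\rho$ on $[0,2\delta^2]$, with
$0\leq g'\leq\lambda$ on $[0,3\delta^2]$, and with
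$|g|+|g'|=O(\lambda\delta^2)$ elsewhere. Put
\[
 \omega=f^*\omega_0+\tfrac12\sum_i d(g(\rho_i)\theta_i).
\]
Where $\rho_i<\delta^2$ for all $i\in I$, the first term and the terms with
$i\notin I$ are pulled back by $\pi_I$. So $\omega$ has the required shape,
with squared norms $\lambda\rho_i$.

Let $\zeta$ be a unit tangent vector, $\zeta_i$ its $i$th normal component, and
$I=\{i:\rho_i\leq2\delta^2\}$. Since $J$ preserves $TD_i$ and induces the given
normal orientation,
$(d\rho_i\wedge\theta_i)(\zeta,J\zeta)\geq c|\zeta_i|^2-C\rho_i$, and
$|(J\zeta)_i|\leq C(|\zeta_i|+\delta)$ for $i\in I$. In local coordinates,
$df(\zeta)-\zeta=O(\delta+\sum_I|\zeta_i|)$. Hence
\[
 \omega(\zeta,J\zeta)\geq c-C\sum_I|\zeta_i|+c\lambda\sum_I|\zeta_i|^2
 -C\delta-C\lambda\delta^2,
\]
with $c,C>0$ independent of $\lambda,\delta$. This is positive if we take
$\lambda$ large and then $\delta$ small.
\end{proof}

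Write $\omega=\omega_0+d\mu$, and let $\psi$ be the usual potential for
$\omega_0$ on $X$, so that $|d\psi|\to\infty$ near $\D$. All the forms
$\omega_0+t\,d\mu$, $0\leq t\leq1$, tame $J$. The derivative of $\psi$ along
the Liouville field of $-d^c\psi+t\mu$ is thus at least $c|d\psi|^2-C|d\psi|$.
So we have not changed the deformation class of the convex structure on $X$.

We now list what we use from \cite[\S\S2--4]{GP2}. There are Hamiltonians
$H^\ell$, whose flows preserve $\D$, with slopes
$w_\ell<\lambda_\ell<w_\ell+1$ and weight-filtered Floer complexes
$CF^*(H^\ell)$. We take $w_\ell=\ell$. For an orbit $x$ in $X$, the log PSS
space $\mathcal M(\bv,x)$ consists of solutions of Floer's equation on
$S=\PP^1\setminus\{0\}$ which are asymptotic to $x$ and meet $\D$ only at
$z_0=\infty$, with multiplicities $\bv$. Near $z_0$ the equation is the
Cauchy--Riemann equation for a tame almost complex structure adapted to $\D$.
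By Lemma \ref{lem:tame} we can, and do, take this to be $J$. For
$w(\bv)\leq w_\ell$ the following hold.
\begin{enumerate}
\item[(F1)] Energy is bounded on $\mathcal M(\bv,x)$, and this space is empty
if $w(x)>w(\bv)$.
\item[(F2)] Gromov--Floer limits of its elements do not break along orbits in
$\D$. This holds whether or not spheres bubble off: see
\cite[Lemma 4.13]{GP1} and its use in \cite[\S\S5.1, 5.4]{GP2}.
\item[(F3)] Counting solutions with $w(x)=w(\bv)$, with leading normal jet
constrained to a cycle, gives an isomorphism from $H^*_{log}(M,\D)$ to
$H^*(\operatorname{gr}CF^*(H^\ell))$ in weights at most $w_\ell$. These maps
commute with continuation, and their limit is the ring isomorphism in
\eqref{eq:ss}.
\end{enumerate}

\section{The log PSS map in the presence of spheres}\label{sec:arcs}

Throughout this section we fix a bound $W$ and consider only vectors with
$w(\bv)\leq W$. We construct a complex which computes \eqref{eq:ss} in these
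weights.

\subsection{Arcs and cylinders}
An \emph{arc} is a holomorphic germ $u:(\C,0)\to M$ whose image is not in $\D$.
Let $\cL_{\bv}$ be the set of arcs with contact orders $\bv$, and $\cL_{\bv,Z}$
the subset with $u(0)\in Z$. For large $j$, the $j$-jets of these arcs form
smooth varieties $\cJ^j_{\bv}=\bigsqcup_Z\cJ^j_{\bv,Z}$. The maps
$\cJ^{j+1}_{\bv,Z}\to\cJ^j_{\bv,Z}\to\mathring N_Z$ are Zariski locally trivial
with affine spaces as fibers.

A \emph{cylinder} in $\cL_{\bv}$ is the preimage of a semialgebraic subset of
some $\cJ^j_{\bv}$. It is \emph{algebraic} if this subset is constructible, and
is a \emph{cell} if the subset is a cooriented submanifold. Real codimension
and density are measured in $\cJ^j_{\bv}$.

Semialgebraic chains are finite sums of oriented semialgebraic submanifolds,
not necessarily closed or bounded, up to subdivision and orientation reversal.
They compute Borel--Moore homology, by triangulation. Their boundary operator
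is local and invariant under analytic isomorphisms \cite[\S9.2]{KS}. Let
$C^*_{\bv}$ be the direct limit over $j$ of the semialgebraic chains on
$\cJ^j_{\bv}$, graded by codimension. Then
$H^*(C^*_{\bv})=\bigoplus_ZH^*(\mathring N_Z)$.

To let the contact order vary, embed $X\subset\C^N$ using a very ample multiple
$cL$. An arc in $\cL_{\bv}$ becomes a Laurent series with a pole of order
$cw(\bv)$, so $U=z^{cW}u$ is holomorphic. For a small closed disc $\Delta$
about $0$, let $\cO$ be the algebra of holomorphic functions on $\Delta$ of
Sobolev class $W^{2,2}$. Let $\cL(\Delta)\subset\cO^N$ be the set of arcs with
$U\in\cO^N$. Each subset $\cL_{\bv}(\Delta)$ is a complex Hilbert submanifold,
whose tangent space consists of the holomorphic sections of
$u^*T_M(-\log\D)$. For large $h$, the truncation $U\bmod z^h$ determines $\bv$
and the $j$-jet of $u$, and is itself determined by a higher jet.

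We write $u_i\to u$ for convergence in some $\cL(\Delta)$. For large $i$, the
discs $u_i$ and $-u$ and a thin annulus in $X$ then form a class
$A_i\in H_2(M)$. If $s$ is a rational section of a line bundle $E$ with no zero
or pole on $u(\partial\Delta)$, then
\begin{equation}\label{eq:argument}
 E\cdot A_i=\deg\operatorname{div}(s\circ u_i)-\deg\operatorname{div}(s\circ u).
\end{equation}
So if $u_i\in\cL_{\bv'}$ and $u\in\cL_{\bv}$, we have $D_l\cdot A_i=v'_l-v_l$.
Shrinking $\Delta$ also gives
\begin{equation}\label{eq:positive}
 E\cdot A_i\geq0\quad\text{for large $i$, if }u(0)\notin\B(E).
\end{equation}
In particular $w(\bv)\leq w(\bv')$. If equality holds, the pole order does not
drop, so the discs converge as maps to $M$ and $\bv=\bv'$. We say that the
sequence has \emph{degree} $d$ if $K\cdot A_i=d$ for large $i$.

\subsection{Finite-dimensional local models}
A map between subsets of Hilbert spaces is called holomorphic if it locally
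extends to a holomorphic map of open sets.

\begin{lem}\label{lem:model}
Fix $j$, and then a large $h$. There are finitely many complex algebraic sets
$Y$ with morphisms $\tr:Y\to(\C[z]/z^h)^N$, and for each arc $u$ a point $y(u)$
in one of them, depending constructibly on a jet of $u$ of fixed order, such
that:
\begin{enumerate}
\item[(a)] For small $\Delta$, a neighborhood of $u$ in $\cL(\Delta)$ is
biholomorphic to a neighborhood of a point $(y(u),b)$ in $Y\times\cO^n$, and
truncation corresponds to $\tr$.
\item[(b)] Suppose $u'$ corresponds to $(y',b')$ in this neighborhood. Then
$(Y,y')$ and the germ at $y(u')$ of the model of $u'$, formed with the same or
a larger $h$, become analytically isomorphic after multiplication by smooth
germs, compatibly with $\tr$.
\item[(c)] In this neighborhood each $\cL_{\bv'}(\Delta)$ is
$Y_{\bv'}\times\cO^n$, where $Y_{\bv'}$ is smooth, constructible, and submerses
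to $\cJ^j_{\bv'}$. If $u\in\cL_{\bv}$ and $u_i=(y_i,b_i)\in\cL_{\bv'}$ converge
to $u$, then for large $i$ the complex dimensions satisfy
\[
 \dim_{y_i}Y_{\bv'}-\dim_{y(u)}Y_{\bv}=-K\cdot A_i.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Since $X$ is smooth, we can make finitely many choices of a coordinate
splitting $\C^N=\C^n\times\C^{N-n}$, polynomials $f=(f_1,\dots,f_{N-n})$
vanishing on $X$, and a polynomial $g$, so that $\{f=0,\,g\neq0\}\subset X$ and
the functions $g\det\partial_2f$ have no common zero on $X$. Here $\partial_2$
is the Jacobian in the second group of variables. Substitute $z^{-cW}U$, with
$U=(U_1,U_2)$, in $f$ and $g$. Multiply by powers of $z$ to get polynomials
$F(z,U)$ and $G(z,U)$ with $z^h\mid G$. Put
\[
 P=G\operatorname{adj}\partial_2F,\qquad Q=G\det\partial_2F.
\]
By the Nullstellensatz there is $e_0$ such that every arc has
$e:=\operatorname{ord}_0Q(U)\leq e_0$ for one of our choices. Use the first
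such choice.

Let $Y$ be the set of triples $(q,\bar U_1,\bar U_2)$, with $q$ a monic
polynomial of degree $e$ and $\bar U_1,\bar U_2$ vectors of polynomials of
degrees less than $3e$ and $2e$, such that
\begin{equation}\label{eq:Y}
 z^h\mid q,\qquad q\mid Q(\bar U),\qquad q\mid F(\bar U),\qquad
 q^3\mid P(\bar U)F(\bar U).
\end{equation}
Set $\tr=\bar U\bmod z^h$ and $y(u)=(z^e,U_1\bmod z^{3e},U_2\bmod z^{2e})$. The
conditions \eqref{eq:Y} are unchanged if $\bar U$ is replaced by
$U=\bar U+(q^3b,q^2\eta)$. This is clear for the first three. Given those,
Taylor expansion shows
\[
 P(U)F(U)\equiv P(\bar U)F(\bar U)+q^2Q(\bar U)\eta\equiv P(\bar U)F(\bar U)
 \pmod{q^3}.
\]

(a) Choose $\Delta$ so that, along $u$, the function $Q$ vanishes only at $0$.
For a nearby arc, let $q$ be the Weierstrass polynomial of $Q(U)$, and divide
to write $U=\bar U+(q^3b,q^2\eta)$. This gives a holomorphic map to
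$Y\times\cO^n$. Conversely, given $(q,\bar U,b)$, consider the equation
$q^{-3}P(U)F(U)=0$ for $\eta$, using the Euclidean quotient off $Y$. At the
base point its derivative in $\eta$ is the unit $q^{-1}Q(U)$. So there is a
unique nearby solution, depending holomorphically on the data. Over $Y$ it
satisfies $PF=0$, hence $F=0$. Since $G(U)\not\equiv0$, it is an arc. The
function $Q(U)$ has $e$ zeros and is divisible by $q$, so the two constructions
are inverse.

(b) Factor the polynomial $q$ of $y'$ according to its distinct roots. By the
Chinese remainder theorem, $(Y,y')$ is a product of germs indexed by these
roots. The factor at $0$ is the model of $u'$ made with the same $F,G$. By the
proof of (a), a factor at another root is a holomorphic retract of an open set
of holomorphic discs in $X$. These form a Hilbert manifold, so that factor is
smooth.

It remains to compare two models $Y,Y'$ of the same arc, which we do on a common
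small disc. The tangent spaces to the two factors $\cO^n$ are closed and of
finite codimension in $T\cL_{\bv}(\Delta)$. Project $\cO^N$ orthogonally to
their intersection. By the implicit function theorem, the fiber through the arc
of this projection on $\cL(\Delta)$ is locally both $Y\times\C^a$ and
$Y'\times\C^{a'}$, compatibly with truncation.

(c) The set $Y_{\bv'}$ is locally a holomorphic retract of
$\cL_{\bv'}(\Delta)$, and the submersion to jets factors through it. For the
last claim, compute in two ways the complex Fredholm index of $U\mapsto U_1$ on
$\cL_{\bv'}(\Delta)$. In the model it is $\dim Y_{\bv'}-3ne$. Intrinsically, it
is minus the number of zeros of the determinant of
$u_i^*T_M(-\log\D)\to\C^n$. This determinant is $z^{ncW}$ times the pullback of
the volume form of $\C^n$, regarded as a rational section of $K$. Do the same
at $u$ and apply \eqref{eq:argument}.
\end{proof}

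\subsection{The corrected differential}
For a cell $\sigma\subset\cL_{\bv'}$, let $\Fr_{\bv,d}(\sigma)$ be the set of
arcs in $\cL_{\bv}\setminus\sigma$ which are limits of sequences in $\sigma$ of
degree $d$. Take $j$ large enough to define $\sigma$. Replace each $Y$ by an
open semialgebraic neighborhood of the points $y(u)$ on which the smoothness
assertions in (c) hold. Then $\sigma$ pulls back to a cooriented submanifold
$\sigma_Y$ of the complex manifold $Y_{\bv'}$. We regard it as a chain on $Y$,
possibly with parts of several dimensions.

\begin{lem}\label{lem:complex}
There is an odd differential $\partial$ on
$C^*=\bigoplus_{w(\bv)\leq W}C^*_{\bv}$ with
$(\partial\sigma)_Y=\partial(\sigma_Y)$ near each $y(u)$ in all sufficiently
fine models. It preserves the weight filtration and induces the usual
differential on each $C^*_{\bv}$. Moreover:
\begin{enumerate}
\item[(a)] $\Fr_{\bv,d}(\sigma)$ is a cylinder of codimension at least
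$\codim\sigma+2d+1$. It is empty for all but finitely many $d$, and is
algebraic if $\sigma$ is.
\item[(b)] For $u\in\Fr_{\bv,d}(\sigma)$ outside a cylinder of codimension
greater than $\codim\sigma+2d+1$, the closure of the degree $d$ part of
$\sigma_Y$ is, near $y(u)$, a finite union of $C^1$ manifolds with a common
boundary. The multiplicity of $\partial\sigma$ there is the signed number of
these sheets. This accounts for all of $\partial\sigma$.
\item[(c)] $\partial[\cL_{\bv,Z}]=0$.
\end{enumerate}
\end{lem}
\begin{proof}
We work over $\Z$ and then extend scalars. Fix $\bv$ and a codimension.
Consider the points of $Y_{\bv}$ near which the corresponding part of
$\partial(\sigma_Y)$ is a non-zero multiple of a cooriented submanifold through
the point. They form a semialgebraic set, so the arcs $u$ for which $y(u)$ is
such a point form a cylinder. The condition, and the cooriented multiplicity,
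are unaffected by analytic isomorphisms and smooth complex factors. By Lemma
\ref{lem:model}(b), in each product neighborhood this cylinder is therefore the
given subset of $Y_{\bv}$ times $\cO^n$. Hence it is a submanifold with locally
constant cooriented multiplicity. Arcs with a given jet are joined by paths on
a common disc, so the multiplicity descends to jets. The sum of these cells
defines $\partial\sigma$. The same lemma shows that it is independent of $h$.
The identity $\partial^2=0$ can now be checked on $Y$. The statements on
weights follow from the discussion after \eqref{eq:positive}.

By Lemma \ref{lem:model}(c), an arc $u\in\cL_{\bv}\setminus\sigma$ lies in
$\Fr_{\bv,d}(\sigma)$ exactly when $y(u)$ lies in the frontier of the part of
$\sigma_Y$ of real dimension $2\dim_{y(u)}Y_{\bv}-2d-\codim\sigma$. The
frontier of a semialgebraic set has smaller dimension, and that of a
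constructible set is constructible. This proves (a). Part (b) is the structure
of a semialgebraic manifold along the generic points of its frontier \cite{Pa}.
In both cases we pass from $Y$ to cylinders as in the first paragraph. For (c),
the frontiers of $\cL_{\bv,Z}$ are algebraic, so their codimension is even and
exceeds $2d+1$.
\end{proof}

\subsection{Comparison with the Floer complex}

\begin{prop}\label{prop:pss}
In weights at most $W$, the spectral sequence of $(C^*,\partial)$ is that of
the weight-truncated symplectic cochain complex. The identification is the
identity of $H^*_{log}(M,\D)$ on the first page.
\end{prop}
\begin{proof}
Fix $\ell\geq W$. By repeatedly adjoining boundaries and primitives, choose a
subcomplex of $C^*$ of countable dimension, compatible with the decomposition
by $\bv$ and with the same first page. It suffices to construct a filtered
chain map from it to $F_WCF^*(H^\ell)$ which induces the map in (F3). Only
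countably many cells are involved, even after including common subdivisions and
decompositions of the cylinders in Lemma \ref{lem:complex}.

\emph{Transversality.} The germ at $z_0$ of a log PSS solution is an arc. Let
$\mathcal M(\sigma,x)$ be the space of solutions whose germ lies in $\sigma$.
We choose the small time-dependent perturbation in $H^\ell$ so that no orbit in
$X$ is constant. Every solution then has non-zero energy density somewhere in
the part of $S$ where the almost complex structure can be varied freely. The
usual unique continuation argument shows that the universal linearized operator
is onto, even on sections vanishing to any fixed order at $z_0$
\cite[\S6]{CM}. The universal jet evaluation is thus a submersion. For generic
data, all our spaces $\mathcal M(\sigma,x)$ are regular.

\emph{Compactness.} Take a sequence $u_i$ in the $\iota$-dimensional part of
$\mathcal M(\sigma,x)$, with $\iota\leq1$, and pass to a Gromov--Floer limit in
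$M$. By (F2), its principal component $u$ and its Floer cylinders have
asymptotics in $X$, so they meet $\D$ positively at isolated points. At any
point other than $z_0$, the local intersection number with $L$ plus the area of
the attached bubbles is zero, because the $u_i$ avoid $\D$ nearby. So there is
neither an intersection nor a bubble at such a point. In particular the $u_i$
converge in $X$ on a small circle about $z_0$. Their pole orders are bounded,
so their germs converge in $\cL(\Delta)$. We need not record the bubbles at
$z_0$.

Pass to a subsequence of some degree $d$, and let $b$ be the number of
non-trivial cylinders. If the germ of $u$ lies in $\sigma$, there is no bubble
and we have ordinary Floer convergence. Otherwise it lies in a cell of some
$\Fr_{\bv,d}(\sigma)$. The index of a log PSS solution is that of a
Cauchy--Riemann operator on the pullback of $T_M(-\log\D)$. Hence the index of
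$u_i$ is the sum of the indices of $u$ and of the cylinders, minus $2d$. By
Lemma \ref{lem:complex}(a), $u$ belongs to a regular moduli space of dimension
at most
\[
 \iota+2d-b-(2d+1)=\iota-b-1.
\]
Thus the zero-dimensional spaces are finite. In dimension one, the only limits
besides Floer breaking are rigid solutions $u$ whose germs are as in Lemma
\ref{lem:complex}(b).

\emph{The new ends.} Fix such a $u$ and a sheet $\Pi\subset Y$ from that lemma.
Consider pairs consisting of an element of $\Pi\times\cO^n$ and a $W^{2,2}$ map
$S\setminus\operatorname{int}\Delta\to X$, asymptotic to $x$, with the same
boundary loop. Restriction to the boundary is a submersion, so these pairs form
a $C^1$ Hilbert manifold with boundary. Floer's equation outside $\Delta$ is a
$C^1$ Fredholm section over it. By elliptic regularity, its zeros are the log
PSS solutions with germ in this sheet. Over $\partial\Pi$ it is the regular
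problem of index zero which defines $u$. By the implicit function theorem its
zero set near $u$ is a half-open interval. Each sheet therefore gives exactly
one end.

For signs, the determinant line of this problem is $\det T\Pi$ tensored with
the determinant line of the operator obtained by fixing the $Y$-coordinate.
Moduli spaces are oriented by capping off at $x$ and deforming to a complex
linear operator. This deformation can be made outside $\Delta$, where it varies
continuously across all the $Y_{\bv}$; on $\Delta$ the problem is already
complex linear. The second factor is thus oriented in the same way for all
contact orders. So each end has the incidence sign of its sheet.

It follows that counting rigid elements of $\mathcal M(\sigma,x)$ defines a
chain map, up to the usual sign depending on degree. It is filtered by (F1).
Its associated graded counts solutions with $w(x)=w(\bv)$, for which there are
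no bubbles. On cohomology this count depends only on the class of the
constraint, by the standard cobordism argument. Taking constraints on the
leading normal jet gives the map in (F3).
\end{proof}

\section{Degenerations of arcs and the minimal model program}\label{sec:mmp}

From now on $W$ exceeds all the weights under discussion. We first bound from
below the weight lost in a degeneration to a general arc, and then show that
the bound is attained at corners.

\subsection{A lower bound}

\begin{lem}\label{lem:lower}
If $\Fr_{\bv,d}(\cL_{\bv'})$ contains a dense cylinder of $\cL_{\bv,Z}$, then
$d\leq-1$ and $w(\bv')-w(\bv)\geq|d|\,\tau(Z)$.
\end{lem}
\begin{proof}
Lemma \ref{lem:complex}(a) gives $2d+1\leq0$. Suppose $Z\not\subset\B(L+rK)$.
Choose an arc $u$ in the given cylinder with $u(0)\notin\B(L+rK)$. Then
\eqref{eq:positive} gives $w(\bv')-w(\bv)+rd\geq0$.
\end{proof}

\subsection{A contracted boundary curve}
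For the rest of this section, $p\in D_1\cap\dots\cap D_n$ is a corner with
$\tau=\tau(p)<\infty$. Choose a rational $\rho>\tau$ and $\eta>0$ with
$\rho<(1-\eta)(\lfloor\tau\rfloor+1)$. Choose $L'=\sum\kappa_i'D_i$, with real
coefficients linearly independent over $\Q$, such that $L-L'$ and
$L'-(1-\eta)L$ are ample.

We use three standard results.
\begin{enumerate}
\item[(B1)] For a projective $\Q$-factorial klt pair with big boundary, the
minimal model program with scaling terminates. The log canonical
$\R$-divisor of such a pair is semiample when it is nef
\cite[Corollaries 1.4.2, 3.9.2]{BCHM}.
\item[(B2)] In a dlt pair, intersections of boundary components of coefficient
one are disjoint unions of normal varieties of the expected dimension. These
are the lc centers, and adjunction to them holds with an effective different
\cite[4.16--4.19]{Ko}.
\item[(B3)] Let $\phi$ be a projective morphism from an lc pair, with minus the
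log canonical divisor $\phi$-ample. If $\mathcal I$ is the ideal of a reduced
union of lc centers, then $R^1\phi_*\mathcal I=0$ \cite[Theorem 8.1]{Fu}.
\end{enumerate}

\begin{lem}\label{lem:mmp}
There is a birational map $M\dashrightarrow M'$ to a normal projective variety,
which extracts no divisor and is an isomorphism near $p$, with the following
properties. After renumbering $D_1,\dots,D_n$, let $C\subset M'$ be the
component of $D_1\cap\dots\cap D_{n-1}$ through $p$.
\begin{enumerate}
\item[(a)] $K$ and the $D_i$ are $\Q$-Cartier on $M'$, and $(M',\D)$ is dlt
near $C$.
\item[(b)] $K\cdot C<0$ and $(L'+\rho K)\cdot C<0$.
\item[(c)] Some integral combination $H$ of $K$ and the $D_i$ is ample and
Cartier on $M'$, and its multiples have the same sections on $M$ and $M'$.
\end{enumerate}
\end{lem}
\begin{proof}
For $t>0$, the divisor $K+L'/t$ is $\R$-linearly equivalent to the log
canonical divisor of a klt pair with big boundary. So we may run the program
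for $L'+\rho K$ with scaling of $L'$. It gives models $M=M_0,M_1,\dots$,
extremal rays $R_j$, and numbers $0=r_{-1}<r_0\leq r_1\leq\dots<\rho$. On
$M_j$, the divisor $L'+tK$ is semiample for $r_{j-1}\leq t\leq r_j$, and
$(L'+r_jK)\cdot R_j=0$. Each step is $K$-negative, so each $(M_j,\D)$ is
$\Q$-factorial and dlt.

The point $p$ lies in the exceptional locus of some step, counting a final Mori
fibration as a step. Otherwise $L'+\rho K$, and hence $L+\rho K$, would be
$\R$-linearly equivalent to an effective divisor missing $p$. By
\cite[Lemma 3.5.3]{BCHM} this contradicts $\rho>\tau$. Let $j$ be the first
such step, put $r=r_j$, and let $i$ be the first index with $r_i=r$.

Choose $t\in(r_{i-1},r)$ linearly independent of the $\kappa'_l$ over $\Q$. Let
$g:M_i\to M'$ be the contraction defined by $L'+tK$. Pullbacks from $M'$ form a
rational subspace of $\operatorname{Pic}(M_i)\otimes\R$. By independence, $K$
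and every $D_l$ are such pullbacks. A curve contracted by $g$ therefore lies in
each $D_l$ that it meets. So no such curve passes through $p$, and by (B2) none
meets the union $T$ of the $n$ one-dimensional strata through $p$. Thus $g$ is
birational and an isomorphism near $T$, and $(M',\D)$ is lc. This gives (a).
The steps before $M_i$ are $(L'+tK)$-negative, so a multiple of a close
rational approximation to $L'+tK$ satisfies (c).

Let $\phi:M'\to M''$ be the contraction defined by $L'+rK$. Since $L'+tK$ is
ample on $M'$ and $t<r$, the divisor $-K$ is $\phi$-ample. Steps $i,\dots,j$
take place over $M''$, so $\phi$ is not quasi-finite at $p$. We claim that
$\phi$ contracts a component of $T$. This is clear if $n=1$. Otherwise (B3)
shows that $\cO_{M''}\to\phi_*\cO_T$ is onto. If $\phi|_T$ were finite, it
would be a closed embedding. But the Zariski tangent space of $T$ at $p$ is all
of $T_pM'$, so $\phi$ would be an immersion at $p$, a contradiction. A
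contracted component $C$ has $K\cdot C<0$ and $(L'+rK)\cdot C=0$, which gives
(b).
\end{proof}

\subsection{Coordinates along the curve}

\begin{lem}\label{lem:chart}
The curve $C$ is a $\PP^1$. After replacing $H$ by a multiple, there is a
section $s$ of $H$ such that the affine variety $V=\{s\neq0\}\subset M'$ meets
$C$ in $C\setminus p$ and misses $D_i$ for $i\geq n$. There are also a cyclic
cover $\tilde V\to V$, with group $G$ of order $m$, and regular eigenfunctions
$y_1,\dots,y_n$ on $\tilde V$, such that:
\begin{enumerate}
\item[(a)] For $i<n$, $y_i$ defines the preimage of $D_i$. The characters of
$y_1,\dots,y_{n-1}$ generate the dual of $G$.
\item[(b)] The map $y:\tilde V\to\C^n$ is \'etale along the preimage $\tilde C$
of $C$, and identifies $\tilde C$ with the $y_n$-axis.
\item[(c)] $mK\cdot C=-1$. The numbers $a_i=mD_i\cdot C$ are integers, with
$a_n=m$ and $a_i=0$ for $i>n$.
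\end{enumerate}
\end{lem}
\begin{proof}
By (B2), $C$ is smooth and $K\cdot C=\deg(K_C+\operatorname{Diff})$. The
different has coefficient one wherever $C$ meets some $D_i$ with $i\geq n$.
Since $K\cdot C<0$, we have $C\cong\PP^1$, and $p$ is the only such point.

Every Zariski neighborhood of $C\setminus p$ contains one of the form
$\{s\neq0\}$. Indeed, for a large multiple of $H$, a section on $C$ vanishing
only at $p$ glues to the zero section on the complement of the neighborhood,
and extends to $M'$ by Serre vanishing. Let $\Lambda\subset\Z^{n-1}$ consist of
those $e$ for which $\sum e_iD_i$ is Cartier along $C$. It has finite index.
Since $\operatorname{Pic}\mathbb A^1=0$, we can choose $V$ so that these
divisors are principal on it. We can also assume that $(V,\D)$ is dlt, that $V$
misses $D_i$ for $i\geq n$, and that
$V\cap D_1\cap\dots\cap D_{n-1}=C\setminus p$.

Trivializing the divisors in a basis of $\Lambda$ makes
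$\bigoplus_{e\in\Z^{n-1}/\Lambda}\cO_V(\sum e_iD_i)$ an algebra. Its spectrum
$\tilde V$ is a normal Galois cover of $V$, \'etale over the smooth locus, with
group $G$ dual to $\Z^{n-1}/\Lambda$. The canonical sections of the
$\cO_V(D_i)$ give $y_1,\dots,y_{n-1}$ as in (a). The cover is again dlt, and
hence Cohen--Macaulay \cite[5.20, 5.22]{KM}. The complete intersection
$\tilde C=\{y_1=\dots=y_{n-1}=0\}$ is generically reduced, hence reduced, and
hence smooth by (B2). So $\tilde V$ is smooth along $\tilde C$.

On $C\setminus p$ the different is therefore $\sum(1-1/m_x)x$, where $m_x$ is
the ramification index of $\tilde C$ over $x$. Its degree is less than one, so
there is at most one branch point. If a character $e$ is trivial on all
stabilizers along $\tilde C$, then $\sum e_iD_i$ is Cartier along $C$, so
$e\in\Lambda$. Hence $G$ is the stabilizer of a point of $\tilde C$. It acts
freely at the generic point, so it is cyclic, say of order $m$. Then
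$\tilde C\cong\mathbb A^1$ and $K\cdot C=-1/m$. Extend a linear coordinate on
$\tilde C$, centered at the fixed point, to an eigenfunction $y_n$. The
remaining assertions follow.
\end{proof}

We need a neighborhood of $\tilde C$ of controlled size. Write
$y'=(y_1,\dots,y_{n-1})$. By (b), $y$ is an open embedding on a $G$-invariant
semialgebraic neighborhood of $\tilde C$. By the {\L}ojasiewicz inequality, its
image contains a tube
\[
 \Omega=\{|y'|<c_0(1+|y_n|)^{-\nu_0}\},
\]
which we regard as an open subset of $\tilde V$. Let $x_1,\dots,x_n$ be local
equations for $D_1,\dots,D_n$ at $p$. For $i<n$, the function $(x_i/y_i)^m$
compares generators of $\cO(mD_i)$ on $V$ and near $p$, so its restriction to
$C$ has order $a_i$ at $p$. Also $y_n^m$ is an affine coordinate on
$C\setminus p$. Hence the functions
\begin{equation}\label{eq:transition}
 x_iy_n^{a_i}/y_i\quad(i<n),\qquad x_ny_n^m
\end{equation}
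have finite non-zero limits as $y_n\to\infty$ along the axis. Using the
{\L}ojasiewicz inequality again, shrink $\Omega$ so that its points tend to $p$
exactly when $y_n\to\infty$, and so that \eqref{eq:transition} have the same
limits in $\Omega$. For the same reason, the image of $\Omega$ contains all
points near $p$ with $\max_{i<n}|x_i|<|x_n|^{\nu_1}$, for some $\nu_1$.

\subsection{A degeneration of multiplicity one}

\begin{prop}\label{prop:degeneration}
The vector $\ba=(a_i)$ has $w(\ba)=\tau$. There is $\nu$ with the following
property. Let $\bv$ have support $\{1,\dots,n\}$, with $v_i\geq\nu v_n$ for
$i<n$. Then there is a closed cooriented hypersurface
$\xi\subset\cL_{\bv+\ba,p}$ such that $[\cL_{\bv,p}]$ has coefficient $\pm1$ in
$\partial\xi$.
\end{prop}
\begin{proof}
\emph{A family of arcs.} Put $b_n=-v_n/m$ and $b_i=v_i+a_ib_n$ for $i<n$. If
$\nu$ is large, an arc $u_0\in\cL_{\bv,p}$ lifts to $\Omega$ on the universal
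cover of a small punctured disc, with monodromy in $G$. By
\eqref{eq:transition} it has the form $y_i=z^{b_i}g_i^0(z)$, where the $g^0_i$
are holomorphic units. Consider
\begin{equation}\label{eq:family}
 y_i=z^{b_i}g_i(z)\quad(i<n),\qquad
 y_n=z^{b_n}\Bigl(g_n(z)+\frac{\epsilon}{z}\Bigr),
\end{equation}
for $(g,\epsilon)$ near $(g^0,0)$ in $\cO^n\times\C$. For $\nu$ large we have
$b_i>\nu_0(1-b_n)$ for $i<n$, so these maps lie in $\Omega$ when $\Delta$ is
small. They have the same monodromy as $u_0$, and descend to maps
$\Delta\setminus0\to V\setminus\D$. By \eqref{eq:transition} they extend
through $p$, with contact orders $\bv$ if $\epsilon=0$ and $\bv+\ba$ if
$\epsilon\neq0$.

We must check that they map into $X$. Outside a closed set
$\Sigma\not\ni p$ of codimension at least two, $M'$ is an open subset of $M$.
The map $y'$ sends the preimage of $\Sigma$ into a hypersurface
$\{\Phi=0\}\subset\C^{n-1}$, and we may take $\Phi$ to be $G$-invariant. Let
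$u_0$ be general, so that the order of $\Phi(y')$ at $z=0$ is the least
possible. Shrink $\Delta$ so that this function has no other zero. For nearby
$g$ the total number of zeros is the same, and the order at $0$ is no smaller.
So there is still no other zero, and \eqref{eq:family} avoids $\Sigma$. The
pole orders are bounded and the boundary values vary continuously, so
\eqref{eq:family} is a continuous family in $\cL(\Delta)$.

\emph{Its weight.} The general arc of $\cL_{\bv,p}$ is thus a limit of arcs of
$\cL_{\bv+\ba}$, so $w(\ba)\geq\tau$ by Lemma \ref{lem:lower}. Apply
\eqref{eq:positive} to the ample class $L'-(1-\eta)L$, and use Lemmas
\ref{lem:mmp}(b) and \ref{lem:chart}(c):
\[
 (1-\eta)w(\ba)\leq\sum\kappa'_ia_i=mL'\cdot C<\rho.
\]
Hence $w(\ba)$ is an integer in $[\tau,\lfloor\tau\rfloor+1)$, and so equals
$\tau$. Lemma \ref{lem:lower} now shows that $\Fr_{\bv,d}(\cL_{\bv+\ba})$ is
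nowhere dense in $\cL_{\bv,p}$ for $d\neq-1$. We take $u_0$ outside these sets.

\emph{There are no other nearby arcs.} Let $u\in\cL_{\bv+\ba,p}$ be close to
$u_0$ in $\cL(\Delta)$, and let $A$ be the class that they form. Then
$K\cdot A=-1$ and $D_i\cdot A=a_i$. Since $H$ is a combination of these
divisors, $H\cdot A=m\delta$, where $\delta=H\cdot C$. The restriction of $s$
to $C$ has order $\delta$ at $p$. If $\nu$ is large, $s\circ u_0$ and
$s\circ u$ therefore have orders $\delta v_n$ and $\delta(v_n+m)$ at $0$. We
may assume that $s\circ u_0$ has no other zero. Regard $s$ as a section on $M$.
By \eqref{eq:argument}, $s\circ u$ has no other zero either.

By Lemma \ref{lem:mmp}(c), $u$ thus defines a holomorphic map
$\Delta\setminus0\to V$. For $i<n$, the function $y_i^m\circ u$ has order
$mb_i$ at $0$. This is also its winding number on $\partial\Delta$, where it is
close to $y_i^m\circ u_0$. So it has no zero in $\Delta\setminus0$. By Lemma
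\ref{lem:chart}(a) the cover is \'etale where $y_1\cdots y_{n-1}\neq0$, so $u$
lifts to $\tilde V$ with the same monodromy as $u_0$. Its coordinates have the
form \eqref{eq:family}, and $(g,\epsilon)$ is close to $(g^0,0)$ because the
boundary values are close. On $\partial\Delta$ the lift lies in $\Omega$, so
$u$ agrees with that member of the family there, and hence everywhere.

\emph{The multiplicity.} By Lemma \ref{lem:chart}(a), some Laurent monomial
$y_n\prod_{i<n}y_i^{e_i}$ is $G$-invariant. Its leading coefficient is a
nowhere zero algebraic function $\chi$ on $\cL_{\bv+\ba,p}$, namely
$\chi=\epsilon\prod g_i(0)^{e_i}$. Let $\xi=\{\chi\in\R_{>0}\}$. On the family
\eqref{eq:family}, $\chi$ can replace $\epsilon$ as a coordinate. Near $u_0$,
the union $\xi\cup\cL_{\bv,p}$ is therefore a single half-space with boundary
$\cL_{\bv,p}$. There is just one sheet in Lemma \ref{lem:complex}(b).
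\end{proof}

\section{Computations of symplectic cohomology}\label{sec:comp}

\subsection{Proof of Theorem \ref{thm:main}}
By Proposition \ref{prop:pss}, we may compute any given differential in
$(C^*,\partial)$ for large $W$. By Lemma \ref{lem:complex}(c), $\SR$ consists
of permanent cycles. Since \eqref{eq:ss} is multiplicative, its differentials
are $\SR$-linear. The ring $\SR$ is Noetherian and $E_1$ is a finite module
over it \cite[\S3.2]{GP2}. Let $B_r\subset E_1$ be the submodule of classes
killed by $d_1,\dots,d_r$. These submodules stabilize, so $d_r=0$ for large
$r$. It suffices to treat finite $r$.

(i) An element of $B_r$ of weight $w$ is the leading term of
$\partial\gamma$, where $\gamma\in F_{w+r}C^*$ and $\partial\gamma\in F_wC^*$.
Up to an ordinary boundary, its component in $\cL_{\bv,Z}$ is supported on the
sets $\Fr_{\bv,d}(\cL_{\bv'})$ with $0<w(\bv')-w\leq r$. If $r<\tau(Z)$, these
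finitely many algebraic cylinders are nowhere dense in $\cL_{\bv,Z}$ by Lemma
\ref{lem:lower}. The component therefore vanishes on a dense Zariski open
subset of some $\cJ^j_{\bv,Z}$. Pull back along a Zariski local section of
$\cJ^j_{\bv,Z}\to\mathring N_Z$ through a point of this subset.

(ii) Number the divisors so that $p\in D_1\cap\dots\cap D_n$. Let
$\theta\in\SR$ be the unit of $H^0(\mathring N_p)$ times $t_1\cdots t_n$. By the
definition of the product on log cohomology,
\[
 E_1[\theta^{-1}]=H^*((\C^*)^n)\otimes\kk[t_1^{\pm1},\dots,t_n^{\pm1}].
\]
Every dense Zariski open subset of $(\C^*)^n$ contains a translate of the
compact torus: choose the translate so that one monomial dominates in a
polynomial vanishing on the complement. Restriction to such a subset is
therefore injective on cohomology. By (i), $B_r[\theta^{-1}]=0$ for
$r<\tau(p)$. Hence
\begin{equation}\label{eq:survive}
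 E_r[\theta^{-1}]=E_1[\theta^{-1}]\qquad\text{for }r\leq\tau(p).
\end{equation}

Suppose $\tau=\tau(p)$ is finite. It is an integer by Proposition
\ref{prop:degeneration}. By \eqref{eq:survive} and $\SR$-linearity, all of
$H^*(\mathring N_p)t^{\bv'}$ survives to $E_\tau$ once $v'_1,\dots,v'_n$ are
large enough. Choose $\bv$ as in Proposition \ref{prop:degeneration}, so large
that this applies to $\bv'=\bv+\ba$. There is then a chain
\[
 \gamma=\xi+(\text{terms of lower weight}),\qquad
 \partial\gamma\in F_{w(\bv)}C^*.
\]
By Lemma \ref{lem:lower}, the terms of lower weight contribute nothing to the
coefficient of $[\cL_{\bv,p}]$ in $\partial\gamma$. This coefficient is
therefore $\pm1$. In $E_\tau[\theta^{-1}]$ we obtain
\[
 d_\tau[\xi]=f(t)+(\text{terms in }H^{>0}((\C^*)^n)),
\]
where $t^{\bv}$ has coefficient $\pm1$ in the Laurent polynomial $f$. The other
terms are nilpotent, so this boundary becomes a unit over $\kk(t_1,\dots,t_n)$.
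A differential algebra in which a unit is a boundary is acyclic. Thus
$\rk_pE_r=0$ for $r>\tau$.

(iii) A finite weight-graded $\SR$-module has a finite filtration whose
quotients are shifts of $\SR/\mathfrak p$, with $\mathfrak p$ a homogeneous
prime. Quotients of Krull dimension less than $n$ contribute $O(w^{n-1})$. The
others are the polynomial rings $\kk[t_i:i\in I]$ of the corners $p\in D_I$.
Such a ring occurs $\rk_p$ times, and has dimension
$w^n/(n!\,\kappa(p))+O(w^{n-1})$ in weights at most $w$. Now apply (ii) and
$E_\infty=\operatorname{gr}SH^*(X)$. \qed

\subsection{Proof of Corollary \ref{cor:growth}}
The growth rate is $\limsup\log a(\lambda)/\log\lambda$, where $a(\lambda)$ is
the rank of the image in $SH^*(X)$ of Floer cohomology of slope $\lambda$ for a
fixed Liouville domain. The space $F_\ell SH^*(X)$ is this image for the slope
$\lambda_\ell\in(\ell,\ell+1)$ and the domain $\bar X_\ell$ of
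\cite[\S2.2]{GP2}. The Liouville coordinate of $\bar X_1$ is bounded on $X$, so
all these domains lie between $\bar X_1$ and a fixed dilate of it. Continuation
maps then show that $\Gamma(X)=\limsup\log\dim F_wSH^*(X)/\log w$.

Part (a) follows from \eqref{eq:weyl}. If $\tau(Z)=\infty$, Theorem
\ref{thm:main}(i) shows that the permanent cycles
$\bigoplus_{\bv}H^0(\mathring N_Z)t^{\bv}$ inject into $E_\infty$. This gives
(b), since $\B_-(K)$ is empty when $K$ is nef. For (c), $\SR$ lies in degree
zero. By \eqref{eq:survive}, the degree $j$ part of $E_\infty$ has rank
$\binom nj$ at every corner. Count as in (iii). \qed

\subsection{Examples}

\begin{example}
Start with a surface pair $(M_0,\D_0)$ for which $K_0=K_{M_0}+\D_0$ is nef.
Blow up a smooth point of $\D_0$ and add the exceptional curve $E$ to the
boundary. For any integer $e\geq1$, take $L=\pi^*L_0-eE$ with $L_0$
sufficiently positive. Then $L+rK=\pi^*(L_0+rK_0)+(r-e)E$. The new corner has
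$\tau=e$ and is killed by $d_e$, while the old corners survive. So the decisive
differential can occur on any page.
\end{example}

\begin{example}\label{ex:quadric}
Let $\D=L$ be the diagonal in $\PP^1\times\PP^1$, and let $\kk=\Q$. Then
$K\sim-L$, so $\tau(\D)=1$. Nevertheless \eqref{eq:ss} degenerates at $E_1$
\cite[\S5.3]{GP2}. A one-dimensional stratum can thus survive past its
threshold. Here there are no corners and $\dim F_wSH^*(X)=2w+2$, so the error
term in \eqref{eq:weyl} cannot in general be improved.
\end{example}

\begin{example}\label{ex:dp7}
Let $M$ be $\PP^2$ blown up at two points, with line class $h$ and exceptional
curves $e_1,e_2$. Take general $D_1\in|h-e_1|$ and $D_2\in|2h-e_2|$, with
$L=D_1+D_2=-K_M$. Then $K\sim0$ and every threshold is infinite. The curves of
$L$-degree one are $e_1$, $e_2$ and $h-e_1-e_2$, and only $e_1$ meets $D_1$.
The open part of $D_1$ is $\C^*$, so there is
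$\alpha\in H^1(\mathring N_{D_1};\Z)$ of degree one on the fiber. The formula
of \cite[\S5.3]{GP2} for differentials on admissible classes gives
$d_1(\alpha t_1)=\pm[e_1\cap X]$. This is non-zero in $H^2(X;\Q)$, because
$e_1$ is not in the span of $D_1$ and $D_2$. So \eqref{eq:ss} does not
degenerate, and the passage to an open subset in Theorem \ref{thm:main}(i) is
necessary.
\end{example}

\end{document}
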